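\documentclass[11pt,reqno]{amsart}

\usepackage{amsthm, amsmath, amssymb, tikz-cd, hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{notation}[theorem]{Notation}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\RO}{\mathcal{RO}}
\newcommand{\cl}{\operatorname{\sf cl}}
\newcommand{\intr}{\operatorname{\sf int}}
\newcommand{\E}{\mathbb{E}}

\begin{document}

\title{Dieudonn\'e's Lemma and Lipschitz Retractions onto $C(X)$}
\author{Claude}
\date{Autonomous unpublished manuscript}


\begin{abstract}
We settle Lindenstrauss's retraction problem for spaces of continuous functions by constructing a compact Hausdorff space $X$ such that $C(X)$ is not a Lipschitz retract of its bidual. The space $X$ can be taken Corson compact. On the other hand, a parametrized form of Dieudonn\'e's lemma shows that $C(X)$ is an absolute Lipschitz retract whenever $X$ is Eberlein compact or $\kappa$-metrizable.
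\end{abstract}

\maketitle

\tableofcontents

\section{Introduction}

Absolute Lipschitz retracts are the nonlinear counterparts of injective Banach spaces, and many of the basic examples are spaces $C(X)$ of continuous real-valued functions on a compact Hausdorff space $X$ (see, e.g., \cite[Ch.~1]{BL00}). If $X$ is extremally disconnected, then $C(X)$ is even linearly injective \cite{Goo50,Nac50}. Lindenstrauss \cite{Lin64} proved that $C(X)$ is an absolute Lipschitz retract when $X$ is metrizable, and Kalton \cite{Kal07} obtained the best constant, which is $2$. The recent preprint \cite{Mon26} treats all monotonically normal compact spaces.

The space $C(X)$ is an absolute Lipschitz retract iff it is a Lipschitz retract of its bidual (see Lemma~\ref{lem: bidual}). These results therefore belong to the problem, raised in \cite{Lin64}, of whether every Banach space is a Lipschitz retract of its bidual. Kalton \cite{Kal11} found a nonseparable Banach space that is not. To our knowledge, the problem has remained open for the spaces $C(X)$, and even for those that are weakly compactly generated. We show that the answer is negative in the first case and positive in the second.

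Our starting point is the approach to Gelfand and de Vries dualities due to Bezhanishvili, Carai, Morandi, and Olberding \cite{BCMO22}. They place $C(X)$ inside the algebra $N(X)$ of normal functions and lift the proximity of regular open sets to $N(X)$. They then use an iteration going back to Dieudonn\'e \cite{Die44} to turn approximate interpolation into exact interpolation by a continuous function. This iteration can be carried out with lattice operations alone. It can thus be run for a whole family of interpolation problems at once, at no cost in the Lipschitz constant.

\begin{theorem}[Dieudonn\'e's lemma with parameters]\label{intro: Dieudonne}
Let $M$ be a metric space and let $a_p,b_p$ $(p\in M)$ be bounded functions on $X$. Suppose that for each $\varepsilon>0$ there is a $\lambda$-Lipschitz map $\Phi_\varepsilon:M\to C(X)$ with $a_p-\varepsilon\le\Phi_\varepsilon(p)\le b_p+\varepsilon$ for all $p$. Then there is a $\lambda$-Lipschitz map $\Phi:M\to C(X)$ with $a_p\le\Phi(p)\le b_p$ for all $p$.
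\end{theorem}

We produce the maps $\Phi_\varepsilon$ in two ways. The first follows the route of \cite{BCMO22} from the de Vries algebra $\RO(X)$ of regular open sets to $N(X)$. It applies whenever interpolants in $\RO(X)$ can be chosen monotonically (see Definition~\ref{def: monotone}).

\begin{theorem}\label{intro: monotone}
If $\RO(X)$ has monotone interpolation, then $C(X)$ is a $2$-absolute Lipschitz retract. This holds for monotonically normal and for $\kappa$-metrizable compact spaces, and hence for all products of compact metrizable spaces and all compact groups.
\end{theorem}

The second way rests on an inequality for finite chains of interpolation problems, which turns out to be necessary as well as sufficient (see Theorem~\ref{thm: chains}). We verify it for Eberlein compacta by deleting coordinates at random.

\begin{theorem}\label{intro: Eberlein}
If $X$ is Eberlein compact, or equivalently if $C(X)$ is weakly compactly generated, then $C(X)$ is a $4$-absolute Lipschitz retract. Moreover, the function given by the Kat\v{e}tov-Tong theorem on $X$ can be chosen to depend on the data in a $3$-Lipschitz way, and $3$ is the least constant that works for all such $X$.
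\end{theorem}

The same inequality indicates how to build a counterexample. Corson compacta generalize Eberlein compacta, and weakly Lindel\"of determined Banach spaces generalize weakly compactly generated ones. Theorem~\ref{intro: Eberlein} survives neither generalization, even if we only ask for uniform continuity on the unit ball.

\begin{theorem}\label{intro: counterexample}
There is a zero-dimensional compact Hausdorff space $X$ for which there is no uniformly continuous retraction of the unit ball of $C(X)^{**}$ onto the unit ball of $C(X)$. In particular, $C(X)$ is not an absolute Lipschitz retract. We may take $X$ to have weight $\aleph_1$. Alternatively, we may take $X$ to be Corson compact with $C(X)$ weakly Lindel\"of determined.
\end{theorem}

In Section~\ref{sec: retracts} we recall how retractions are related to insertion, and in Section~\ref{sec: Dieudonne} we prove Theorem~\ref{intro: Dieudonne} and the chain criterion. Sections~\ref{sec: de Vries}, \ref{sec: Eberlein}, and \ref{sec: trees} contain the proofs of Theorems~\ref{intro: monotone}, \ref{intro: Eberlein}, and \ref{intro: counterexample}, respectively. Section~\ref{sec: summary} compares the results and lists what they leave undecided. The counterexample depends on one combinatorial lemma. Its proof is set-theoretic and plays no other role, so it is given in an appendix. We work in ZFC throughout.

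\section{Lipschitz retracts and insertion operators}\label{sec: retracts}

From now on, $X$ is a nonempty compact Hausdorff space and $B(X)$ is the Banach space of bounded real-valued functions on $X$ with the sup norm. We write $\chi_A$ for the characteristic function of a set $A$. A $1$-Lipschitz map is called \emph{nonexpansive}.

\begin{definition}
A metric space $E$ is a \emph{$\lambda$-absolute Lipschitz retract} if each metric space containing $E$ isometrically admits a $\lambda$-Lipschitz retraction onto $E$. It is an \emph{absolute Lipschitz retract} if this holds for some $\lambda$.
\end{definition}

The next lemma is well known.

\begin{lemma}\label{lem: bidual}
There is a linear map $B(X)\to C(X)^{**}$ of norm $1$ that is the identity on $C(X)$. Moreover, the following are equivalent.
\begin{enumerate}
\item $C(X)$ is a $\lambda$-absolute Lipschitz retract.
\item There is a $\lambda$-Lipschitz retraction $C(X)^{**}\to C(X)$.
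\item There is a $\lambda$-Lipschitz retraction $B(X)\to C(X)$.
\end{enumerate}
\end{lemma}

\begin{proof}
The bidual is isometric to $C(Z)$ for an extremally disconnected compact space $Z$. Therefore, bounded linear maps into it extend with the same norm \cite{Goo50,Nac50}. This gives the first statement, and with it (2)$\Rightarrow$(3). The implication (1)$\Rightarrow$(2) is clear. For (3)$\Rightarrow$(1), let $M$ contain $C(X)$ isometrically. Applying McShane's theorem \cite{McS34} at each point of $X$, we extend the inclusion $C(X)\to B(X)$ to a nonexpansive map $M\to B(X)$, which we then compose with the retraction.
\end{proof}

For $f\in B(X)$, let $f^*$ be the least upper semicontinuous function above $f$, and $f_*$ the greatest lower semicontinuous function below $f$. The maps $f\mapsto f^*$ and $f\mapsto f_*$ preserve order and commute with the addition of constants, so they are nonexpansive.

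\begin{notation}
Let $Q(X)$ be the set of pairs $p=(g,h)$ of bounded functions on $X$ such that $g$ is upper and $h$ is lower semicontinuous. We use the metric on $Q(X)$ given by the norm $\|(g,h)\|=\max\{\|g\|,\|h\|\}$, and set
\[
e(g,h)=\|(g-h)\vee 0\| \quad\mbox{and}\quad P(X)=\{p\in Q(X): e(p)=0\}.
\]
The function $e$ is $2$-Lipschitz.
\end{notation}

By the Kat\v{e}tov-Tong theorem, for each $(g,h)\in P(X)$ there is a continuous function between $g$ and $h$. Lipschitz choices of this function are used in \cite{Mon26} to construct retractions, and we borrow the terminology from there.

\begin{definition}
An \emph{insertion operator} on $X$ is a map $\Phi:P(X)\to C(X)$ such that $g\le\Phi(g,h)\le h$ for all $(g,h)\in P(X)$.
\end{definition}

\section{Chains and the Dieudonn\'e lemma}\label{sec: Dieudonne}

We begin with Theorem~\ref{intro: Dieudonne}. As in \cite[Sec.~4]{BCMO22}, the point is to keep each approximate interpolant within $2^{-n}$ of the previous one.

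\begin{proof}[Proof of Theorem~\ref{intro: Dieudonne}]
Set $\Psi_n=\Phi_{2^{-n}}$. Define $c_n:M\to C(X)$ by $c_1=\Psi_1$ and
\[
c_{n+1}(p)=\bigl[\Psi_{n+1}(p)\vee(c_n(p)-2^{-n})\bigr]\wedge(c_n(p)+2^{-n}).
\]
We have $\|f\vee g-f'\vee g'\|\le\max\{\|f-f'\|,\|g-g'\|\}$, and likewise for meets. Therefore, each $c_n$ is $\lambda$-Lipschitz. We claim that $a_p-2^{-n}\le c_n(p)\le b_p+2^{-n}$. This is true for $n=1$. If it is true for $n$, then
\begin{align*}
c_{n+1}(p)&\ge\Psi_{n+1}(p)\wedge(c_n(p)+2^{-n})\ge a_p-2^{-(n+1)},\\
c_{n+1}(p)&\le\Psi_{n+1}(p)\vee(c_n(p)-2^{-n})\le b_p+2^{-(n+1)}.
\end{align*}
Finally, $\|c_{n+1}(p)-c_n(p)\|\le2^{-n}$. Thus, $\Phi(p)=\lim c_n(p)$ exists in $C(X)$, and $\Phi$ has the required properties.
\end{proof}

To apply this, it is enough to prescribe a modulus of continuity for $\Phi(p)$ when $p$ ranges over a dense set. The values of $\Phi$ can then be obtained from McShane's formula.

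\begin{definition}
Let $(M,\rho)$ be a metric space, $D\subseteq M$, and $d_p$ a continuous pseudometric on $X$ for each $p\in D$. A \emph{chain} over $D$ consists of $p_1,\dots,p_m\in D$ and $x_0,\dots,x_m\in X$, where $m\ge1$ and repetitions are allowed. Its \emph{length} and \emph{cost} are
\[
L=\sum_{i=1}^{m-1}\rho(p_i,p_{i+1}) \quad\mbox{and}\quad \sigma=\sum_{i=1}^m d_{p_i}(x_{i-1},x_i).
\]
\end{definition}

\begin{theorem}\label{thm: chains}
Let $p\mapsto a_p$ and $p\mapsto b_p$ be continuous maps from a metric space $(M,\rho)$ to $B(X)$, and let $\lambda>0$. The following are equivalent.
\begin{enumerate}
\item There is a $\lambda$-Lipschitz map $\Phi:M\to C(X)$ with $a_p\le\Phi(p)\le b_p$ for all $p$.
\item For each $\varepsilon>0$ there are a dense set $D\subseteq M$ and continuous pseudometrics $d_p$ $(p\in D)$ on $X$ such that every chain over $D$ satisfies
\[
a_{p_1}(x_0)-b_{p_m}(x_m)\le\lambda L+\sigma+\varepsilon.
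\]
\end{enumerate}
\end{theorem}

\begin{proof}
(1)$\Rightarrow$(2). Take $D=M$ and $d_p(x,y)=|\Phi(p)(x)-\Phi(p)(y)|$. By the triangle inequality, $\Phi(p_1)(x_0)-\Phi(p_m)(x_m)\le\lambda L+\sigma$.

(2)$\Rightarrow$(1). Fix $\varepsilon$. For $p\in D$ and $x\in X$, let $\Phi_\varepsilon(p)(x)$ be the sup of $a_{p_1}(x_0)-\lambda L-\sigma$ over all chains with $p_m=p$ and $x_m=x$. The chain with $m=1$ and $x_0=x_1=x$ shows that $a_p\le\Phi_\varepsilon(p)$, and (2) shows that $\Phi_\varepsilon(p)\le b_p+\varepsilon$. Appending $q\in D$ and $y\in X$ to a chain gives
\[
\Phi_\varepsilon(q)(y)\ge\Phi_\varepsilon(p)(x)-\lambda\rho(p,q)-d_q(x,y).
\]
Taking $q=p$, we see that $\Phi_\varepsilon(p)$ is continuous. Taking $y=x$, we see that $\Phi_\varepsilon:D\to C(X)$ is $\lambda$-Lipschitz. Since $C(X)$ is complete, $\Phi_\varepsilon$ extends to a $\lambda$-Lipschitz map on $M$, and by continuity $a_p\le\Phi_\varepsilon(p)\le b_p+\varepsilon$ for all $p\in M$. Now apply Theorem~\ref{intro: Dieudonne}.
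\end{proof}

\section{De Vries algebras and monotone interpolation}\label{sec: de Vries}

We recall (see \cite{BCMO22}) that the proximity on $\RO(X)$ is given by $U\prec V$ iff $\cl U\subseteq V$. A function $f\in B(X)$ is \emph{normal} if $f=(f^*)_*$. The set $N(X)$ of normal functions contains $C(X)$, and $f\mapsto(f^*)_*$ is a nonexpansive retraction of $B(X)$ onto $N(X)$ (see \cite{Dil50a}). The \emph{Kat\v{e}tov-Tong proximity} on $N(X)$ is given by $f\lhd g$ iff $f^*\le g$. We view $\lhd$ as a metric subspace of $B(X)\times B(X)$ with the maximum norm.

\begin{definition}\label{def: monotone}
We say that $\RO(X)$ has \emph{monotone interpolation} if to each pair $U\prec V$ we can assign $W(U,V)\in\RO(X)$ so that
\begin{enumerate}
\item[(MI1)] $U\prec W(U,V)\prec V$;
\item[(MI2)] $U\subseteq U'$ and $V\subseteq V'$ imply $W(U,V)\subseteq W(U',V')$.
\end{enumerate}
\end{definition}

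This is the restriction to regular sets of \emph{monotone normality} \cite{HLZ73}. The latter asks for open sets $O(A,V)$ with $A\subseteq O(A,V)\subseteq\cl O(A,V)\subseteq V$, defined for each closed $A$ and open $V\supseteq A$ and increasing in both variables.

A second source of examples is the class of \emph{$\kappa$-metrizable} spaces of Shchepin \cite{Shc76,Shc80}, who proved that it contains all products of compact metrizable spaces and all compact groups. Such a space carries a nonnegative function $\delta(x,A)$, defined for points $x$ and regular closed sets $A$, that is continuous in $x$, is decreasing in $A$, and vanishes iff $x\in A$. (There is one more axiom, which we do not need. We may assume that $\delta\le1$ and $\delta(x,\varnothing)=1$.)

\begin{lemma}\label{lem: examples}
If $X$ is monotonically normal or $\kappa$-metrizable, then $\RO(X)$ has monotone interpolation.
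\end{lemma}

\begin{proof}
Let $U\prec V$. In the first case set $O=O(\cl U,V)$, and in the second set
\[
O=\{x\in X:\delta(x,\cl U)<\delta(x,X\setminus V)\}.
\]
In either case $O$ is open, increases with $U$ and $V$, and satisfies $\cl U\subseteq O\subseteq\cl O\subseteq V$. Thus, we may take $W(U,V)=\intr\cl O$.
\end{proof}

The next lemma is the monotone form of Urysohn's lemma (cf.~\cite{Bor73}).

\begin{lemma}\label{lem: Urysohn}
Suppose that $\RO(X)$ has monotone interpolation. Then there are continuous functions $u(U,V):X\to[0,1]$, defined for $U\prec V$ and increasing in $U$ and $V$, such that $u(U,V)$ is $1$ on $U$ and $0$ off $V$.
\end{lemma}

\begin{proof}
Set $W_0=V$ and $W_1=U$. If $r<s$ are consecutive multiples of $2^{-n}$ in $[0,1]$ for which $W_s\prec W_r$ are already defined, set $W_{(r+s)/2}=W(W_s,W_r)$. By (MI1), $W_s\prec W_r$ for all dyadic $r<s$. The finitely-valued normal functions $2^{-n}\sum_{k=1}^{2^n}\chi_{W_{k/2^n}}$ converge uniformly to
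\[
u(U,V)(x)=\sup\bigl(\{0\}\cup\{r:x\in W_r\}\bigr),
\]
which is continuous by the usual proof of Urysohn's lemma. By (MI2) and induction, each $W_r$ increases with $U$ and $V$, and hence so does $u(U,V)$.
\end{proof}

We now lift monotone interpolation from $\RO(X)$ to $N(X)$.

\begin{theorem}\label{thm: lift}
If $\RO(X)$ has monotone interpolation, then there is a nonexpansive map $\Phi:{\lhd}\to C(X)$ such that $f\le\Phi(f,g)\le g$ whenever $f\lhd g$.
\end{theorem}

\begin{proof}
For $f\in N(X)$ and $t\in\mathbb R$, set $U_t(f)=\intr\cl\{f>t\}$. Then $\cl U_t(f)\subseteq\{f^*\ge t\}$. Since $f=(f^*)_*$, it follows that
\[
\{f>t\}\subseteq U_t(f)\subseteq\{f\ge t\}.
\]
Let $f\lhd g$ and $\varepsilon>0$. We have $\cl U_t(f)\subseteq\{g\ge t\}\subseteq U_{t-\varepsilon}(g)$, so Lemma~\ref{lem: Urysohn} provides $u_t=u(U_t(f),U_{t-\varepsilon}(g))$. The function $t\mapsto u_t(x)$ is decreasing, equals $1$ for $t<f(x)$, and equals $0$ for $t>g(x)+\varepsilon$. Therefore,
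\[
\Phi_\varepsilon(f,g)(x)=r+\int_r^\infty u_t(x)\,dt
\]
does not depend on the choice of $r\le\inf f$, and $f\le\Phi_\varepsilon(f,g)\le g+\varepsilon$. Because the integrand is monotone with values in $[0,1]$, the Riemann sums over $[r,\sup g+\varepsilon]$ converge uniformly in $x$. Thus, $\Phi_\varepsilon(f,g)\in C(X)$.

The map $\Phi_\varepsilon$ is increasing in both variables. Also, $U_t(f+c)=U_{t-c}(f)$ for $c\in\mathbb R$, so $\Phi_\varepsilon(f+c,g+c)=\Phi_\varepsilon(f,g)+c$. If $c$ is the distance between $(f,g)$ and $(f',g')$, then
\[
\Phi_\varepsilon(f,g)\le\Phi_\varepsilon(f'+c,g'+c)=\Phi_\varepsilon(f',g')+c.
\]
Consequently, $\Phi_\varepsilon$ is nonexpansive, and Theorem~\ref{intro: Dieudonne} yields $\Phi$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{intro: monotone}]
For $f\in N(X)$, set $r(f)=\|f^*-f\|/2$. Then $r$ is nonexpansive, vanishes on $C(X)$, and satisfies $f-r(f)\lhd f+r(f)$. Therefore, with $\Phi$ as in Theorem~\ref{thm: lift}, the map $f\mapsto\Phi(f-r(f),f+r(f))$ is a $2$-Lipschitz retraction of $N(X)$ onto $C(X)$. Compose it with the nonexpansive retraction of $B(X)$ onto $N(X)$, and apply Lemmas~\ref{lem: bidual} and~\ref{lem: examples}.
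\end{proof}

\section{Eberlein compacta and random cutoffs}\label{sec: Eberlein}

We recall that $X$ is \emph{Eberlein compact} if it is homeomorphic to a weakly compact subset of a Banach space. By \cite{AL68}, this happens iff $C(X)$ is weakly compactly generated, and the Banach space can then be taken to be $c_0(\Gamma)$ for some set $\Gamma$. Splitting each coordinate into its positive and negative parts and rescaling, we may assume that $X$ is a closed subspace of the product $[0,1]^\Gamma$ and $X\subseteq c_0(\Gamma)$. We fix such an $X$ and set
\[
Y=\{y\in[0,1]^\Gamma: y\le x\mbox{ for some }x\in X\}.
\]
Then $X\subseteq Y\subseteq c_0(\Gamma)$. Also, $Y$ is compact since it is the image of $X\times[0,1]^\Gamma$ under coordinatewise multiplication. Topological notions on $Y$ refer to the product topology, while Lipschitz conditions refer to the sup norm of $c_0(\Gamma)$.

Our first goal is to show that, on average, an upper semicontinuous function hardly decreases when all but finitely many coordinates are deleted. By a \emph{cutoff} we mean a random finite subset $F$ of $\Gamma$ that takes only finitely many values. We write $\E$ for expectation.

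\begin{lemma}\label{lem: cutoff}
Let $n\ge1$, let $\mathcal U$ be a finite set of upper semicontinuous $n$-Lipschitz functions $Y\to\mathbb R$, and let $\varepsilon>0$. Then there is a cutoff $F$ such that
\[
u(y)\le\E\,u(y\chi_F)+\varepsilon\quad\mbox{for all }u\in\mathcal U\mbox{ and }y\in Y.
\]
\end{lemma}

\begin{proof}
Set $\eta=\varepsilon/4$. We first show that for each finite $G\subseteq\Gamma$ there is a finite $G'\supseteq G$ such that
\begin{equation}\label{eq: cutoff}
u(y)\le u(y\chi_G)+3\eta+n\|y\chi_{G'\setminus G}\|\quad\mbox{for all }u\in\mathcal U\mbox{ and }y\in Y. \tag{5.1}
\end{equation}
Let $Z$ be the finite set of those $z\in Y$ that vanish off $G$ and whose coordinates are integer multiples of $\eta/n$. By upper semicontinuity, there is a finite $G'\supseteq G$ such that $u(y')\le u(z)+\eta$ whenever $u\in\mathcal U$, $z\in Z$, and $y'\in Y$ agrees with $z$ on $G'$. Given $y\in Y$, round the coordinates of $y\chi_G$ down to obtain $z\in Z$, and set $y'=z+y\chi_{\Gamma\setminus G'}$. Then $0\le y'\le y$, so $y'\in Y$, and $y'$ agrees with $z$ on $G'$. Therefore,
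\[
u(y')\le u(z)+\eta\le u(y\chi_G)+2\eta.
\]
Since $\|y-y'\|\le\eta/n+\|y\chi_{G'\setminus G}\|$, we obtain \eqref{eq: cutoff}.

Now set $G_1=\varnothing$, $G_{j+1}=G_j'$, and $\psi_j(y)=\|y\chi_{G_{j+1}\setminus G_j}\|$. The functions $\psi_j:Y\to[0,1]$ are continuous, and they tend to $0$ pointwise because $Y\subseteq c_0(\Gamma)$. By dominated convergence, they tend to $0$ weakly in $C(Y)$. Thus, by Mazur's theorem, some finite convex combination $\sum_j t_j\psi_j$ has norm at most $\eta/n$. Let $F$ be $G_j$ with probability $t_j$. Averaging \eqref{eq: cutoff} completes the proof.
\end{proof}

To make the lemma applicable, we regularize. For $(g,h)\in Q(X)$, an integer $n\ge1$, and $y\in Y$, set
\[
g^{[n]}(y)=\sup_{x\in X}\bigl(g(x)-n\|x-y\|\bigr)\quad\mbox{and}\quad h_{[n]}(y)=\inf_{x\in X}\bigl(h(x)+n\|x-y\|\bigr).
\]
Both functions are $n$-Lipschitz, and $g\le g^{[n]}$ and $h_{[n]}\le h$ on $X$. Since the norm is lower semicontinuous and $X$ is compact, $g^{[n]}$ and $-h_{[n]}$ are upper semicontinuous. In addition, the maps $g\mapsto g^{[n]}$ and $h\mapsto h_{[n]}$ are nonexpansive.

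\begin{lemma}\label{lem: level}
For each $p=(g,h)\in Q(X)$ and $\eta>0$ there is $n\ge1$ such that
\[
g^{[n]}(y)-h_{[n]}(y')\le e(p)+\eta+n\|y-y'\|\quad\mbox{for all }y,y'\in Y.
\]
\end{lemma}

\begin{proof}
The sets $\{(x,x')\in X^2:g(x)-h(x')-n\|x-x'\|\ge e(p)+\eta\}$ are closed, decrease with $n$, and have empty intersection. By compactness, one of them is empty. For this $n$ the statement follows from $\|x-x'\|\le\|x-y\|+\|y-y'\|+\|y'-x'\|$.
\end{proof}

The following estimate is the heart of the section.

\begin{proposition}\label{prop: estimate}
Let $M\subseteq Q(X)$ and $\varepsilon>0$. There are a dense set $D\subseteq M$ and continuous pseudometrics $d_p$ $(p\in D)$ on $X$ such that every chain over $D$, with $p_i=(g_i,h_i)$, satisfies
\[
g_1(x_0)-h_m(x_m)\le3L+\sigma+\max_i e(p_i)+\varepsilon.
\]
\end{proposition}

\begin{proof}
Set $\eta=\varepsilon/3$. For $k\ge1$, let $D_k$ be a maximal subset of $M$ whose distinct points are at least $2^{-k}$ apart. Then $D=\bigcup_kD_k$ is dense in $M$. For $p=(g,h)\in D$, let $k(p)$ be the least $k$ with $p\in D_k$, and set
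\[
\varepsilon_p=\frac{\eta\,4^{-k(p)}}{1+\|p\|}.
\]
Let $n_p$ be given by Lemma~\ref{lem: level}. Let $F_p$ be the cutoff given by Lemma~\ref{lem: cutoff} for $\varepsilon_p$ and the $n_p$-Lipschitz functions $g^{[n]}$ and $-h_{[n]}$, where $1\le n\le n_p$. If $G_p$ is the union of the values of $F_p$, then $G_p$ is finite, and so
\[
d_p(x,x')=n_p\|(x-x')\chi_{G_p}\|
\]
is a continuous pseudometric on $X$.

Consider a chain over $D$. If $\|p_i\|\le L$ for some $i$, then
\[
g_1(x_0)-h_m(x_m)\le\|p_1\|+\|p_m\|\le2\|p_i\|+L\le3L,
\]
and we are done. Thus, we may assume that $L<\|p_i\|$ for each $i$. Let $A=\{p_1,\dots,p_m\}$. Listing the points of $A\cap D_k$ in order of first appearance shows that there are at most $1+2^kL$ of them. Therefore,
\begin{equation}\label{eq: errors}
\sum_{p\in A}\varepsilon_p\le\sum_{k\ge1}(1+2^kL)\frac{\eta\,4^{-k}}{1+L}\le\eta. \tag{5.2}
\end{equation}

Choose $j$ for which $n:=n_{p_j}$ is least, and set $u_i=(g_i)^{[n]}$ and $v_i=(h_i)_{[n]}$. Take the cutoffs $F_p$ $(p\in A)$ to be independent, and let $F$ be their intersection. Define random points of $Y$ by $y_0=x_0$ and $y_i=y_{i-1}\chi_{F_{p_i}}$. If $p_i$ occurs earlier in the chain, then $y_i=y_{i-1}$. Otherwise, $F_{p_i}$ is independent of $y_{i-1}$, and since $n\le n_{p_i}$, we have
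\[
\E\,u_i(y_{i-1})\le\E\,u_i(y_i)+\varepsilon_{p_i}.
\]
Also, $u_i\le u_{i+1}+\|p_i-p_{i+1}\|$ for $i<m$. Combining these inequalities with \eqref{eq: errors} gives
\[
g_1(x_0)\le u_1(y_0)\le\E\,u_m(x_0\chi_F)+L+\eta.
\]
The same argument, applied to the functions $-v_i$ and the reversed chain, gives
\[
-h_m(x_m)\le-\E\,v_1(x_m\chi_F)+L+\eta.
\]
Because $\|p_1-p_j\|+\|p_j-p_m\|\le L$, the choice of $n_{p_j}$ yields
\begin{align*}
u_m(x_0\chi_F)-v_1(x_m\chi_F)&\le u_j(x_0\chi_F)-v_j(x_m\chi_F)+L\\
&\le e(p_j)+\eta+n\|(x_0-x_m)\chi_F\|+L.
\end{align*}
Finally, $F\subseteq G_{p_i}$ and $n\le n_{p_i}$ for each $i$, so $n\|(x_0-x_m)\chi_F\|\le\sigma$. Taking expectations and adding, we obtain $g_1(x_0)-h_m(x_m)\le3L+\sigma+e(p_j)+3\eta$.
\end{proof}

\begin{theorem}\label{thm: Eberlein}
Let $X$ be Eberlein compact.
\begin{enumerate}
\item There is a $3$-Lipschitz insertion operator on $X$.
\item $C(X)$ is a $4$-absolute Lipschitz retract.
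\end{enumerate}
\end{theorem}

\begin{proof}
(1) Take $M=P(X)$, on which $e$ vanishes. By Proposition~\ref{prop: estimate}, condition (2) of Theorem~\ref{thm: chains} holds with $\lambda=3$, $a_{(g,h)}=g$, and $b_{(g,h)}=h$.

(2) Take $M=Q(X)$, and for $p=(g,h)$ set $a_p=g-e(p)/2$ and $b_p=h+e(p)/2$. Since $e$ is $2$-Lipschitz, every chain satisfies
\[
2e(p_i)\le e(p_1)+2\|p_1-p_i\|+e(p_m)+2\|p_i-p_m\|\le e(p_1)+e(p_m)+2L.
\]
Therefore, Proposition~\ref{prop: estimate} gives $a_{p_1}(x_0)-b_{p_m}(x_m)\le4L+\sigma+\varepsilon$. By Theorem~\ref{thm: chains}, there is a $4$-Lipschitz map $\Phi:Q(X)\to C(X)$ with $a_p\le\Phi(p)\le b_p$. If $f\in C(X)$ and $p=(f,f)$, then $a_p=b_p=f$. Thus, $f\mapsto\Phi(f^*,f_*)$ is a $4$-Lipschitz retraction of $B(X)$ onto $C(X)$, and Lemma~\ref{lem: bidual} applies.
\end{proof}

The next example completes the proof of Theorem~\ref{intro: Eberlein}. It also shows that nonexpansive insertion operators need not exist on Eberlein compacta.

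\begin{proposition}
Let $A$ and $B$ be the one-point compactifications of an uncountable and a countably infinite discrete space, respectively. Then the Eberlein compact space $A\times B$ has no $\lambda$-Lipschitz insertion operator with $\lambda<3$.
\end{proposition}

\begin{proof}
Set $H=A\times\{\infty\}$ and $V=\{\infty\}\times B$. For isolated points $a\in A$ and $b\in B$, define
\[
p_a=\bigl(\chi_H+2\chi_{\{(a,\infty)\}},\ 3-2\chi_V\bigr)\quad\mbox{and}\quad q_b=\bigl(2\chi_H,\ 3-\chi_V-2\chi_{\{(\infty,b)\}}\bigr).
\]
Then $p_a,q_b\in P(A\times B)$ and $\|p_a-q_b\|=1$. If $\Phi$ is a $\lambda$-Lipschitz insertion operator, then $\Phi(p_a)(a,\infty)=3$ and $\Phi(q_b)(\infty,b)=0$. A continuous function on $A$ differs from its value at $\infty$ at only countably many points. Since $B$ is countable, there is an isolated $a$ such that $\Phi(q_b)(a,b)=0$ for every isolated $b$. Therefore, $\Phi(p_a)(a,b)\le\lambda$ for every such $b$. Letting $b\to\infty$ gives $3\le\lambda$.
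\end{proof}

\section{Trees and Corson compacta}\label{sec: trees}

In view of Theorem~\ref{thm: chains}, a counterexample requires chains of small length and cost along which the values of the functions rise substantially, however the pseudometrics are chosen. We obtain them from interlacing finite subsets of a tree. The use of interlacing subsets of $\omega_1$ as a nonlinear obstruction is taken from Kalton \cite{Kal11}; see also the earlier work of Pelant, Holick\'y, and Kalenda \cite{PHK06} on $C[0,\omega_1]$.

We use two trees. The first is $\omega_1$. For the second, fix a stationary set $S\subseteq\omega_1$ with stationary complement, and let $T(S)$ be the set of nonempty compact subsets of $S$, ordered by end-extension (see \cite{Tod84}). Each linearly ordered subset of $T(S)$ is countable, since otherwise its union would be a closed unbounded subset of $\omega_1$ contained in $S$. The following lemma is proved in the Appendix.

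\begin{lemma}\label{lem: interlacing}
Let $T$ be $\omega_1$ or $T(S)$, and let $n,m\ge1$. Suppose that a finite set $F(s)\subseteq T$ is assigned to each linearly ordered $m$-element set $s\subseteq T$. Then there are $t_1<\dots<t_{nm}$ in $T$ such that, setting
\[
s_j=\{t_j,t_{n+j},\dots,t_{(m-1)n+j}\}\quad\mbox{and}\quad I=\{t\in T:t_1\le t\le t_{nm}\},
\]
the sets $F(s_1)\cap I,\dots,F(s_n)\cap I$ are pairwise disjoint.
\end{lemma}

We call a subset of a tree $T$ a \emph{segment} if it is linearly ordered and order convex. A failure of either condition is witnessed by at most three points, so the segments form a closed subset of $\{0,1\}^T$.

\begin{definition}
For a tree $T$ and $n\ge1$, let
\[
X_n(T)=\{i\chi_J+\chi_A: i\in\{0,\dots,n-1\},\ J\mbox{ is a segment},\ A\subseteq J\},
\]
a subspace of the product $\{0,\dots,n\}^T$. Let $X(T)$ be the one-point compactification of the topological sum of the spaces $X_n(T)$.
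\end{definition}

The triples $(i,J,A)$ in this definition form a compact space, of which $X_n(T)$ is a continuous image. Therefore, $X(T)$ is a zero-dimensional compact Hausdorff space in which each $X_n(T)$ is clopen.

\begin{theorem}\label{thm: no retraction}
Let $T$ be $\omega_1$ or $T(S)$, and let $X=X(T)$. No uniformly continuous map from the unit ball of $B(X)$ to $C(X)$ is the identity on the unit ball of $C(X)$.
\end{theorem}

\begin{proof}
Suppose that $R$ is such a map. Choose $n\ge4$ and then $m\ge1$ so that
\begin{align*}
\|f-g\|\le1/n&\ \mbox{ implies }\ \|Rf-Rg\|\le1/8,\\
\|f-g\|\le1/m&\ \mbox{ implies }\ \|Rf-Rg\|\le1/(8n).
\end{align*}
For each $x\in X_n(T)$, fix one representation $x=i\chi_J+\chi_A$ and set $\bar x=i\chi_J$. For a linearly ordered $m$-element set $s\subseteq T$, define $\varphi_s,f_s:X\to[0,1]$ to be $0$ off $X_n(T)$, and for $x\in X_n(T)$ set
\[
\varphi_s(x)=\frac1{nm}\sum_{t\in s}x(t)\quad\mbox{and}\quad f_s(x)=\frac1{nm}\sum_{t\in s}\bar x(t).
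\]
Then $\varphi_s$ is continuous and $\|f_s-\varphi_s\|\le1/n$. Since $R\varphi_s=\varphi_s$, we have
\begin{equation}\label{eq: close}
\|Rf_s-\varphi_s\|\le1/8. \tag{6.1}
\end{equation}
Because $Rf_s$ is continuous on the compact space $X_n(T)$, there is a finite set $F(s)\subseteq T$ such that
\begin{equation}\label{eq: finite}
|Rf_s(x)-Rf_s(y)|\le1/(8n)\quad\mbox{whenever }x,y\in X_n(T)\mbox{ agree on }F(s). \tag{6.2}
\end{equation}
Let $t_1,\dots,t_{nm}$, the sets $s_1,\dots,s_n$, and the segment $I$ be given by Lemma~\ref{lem: interlacing}, and write $c_j=Rf_{s_j}$.

If $J$ is a segment, then $\{k:t_k\in J\}$ is an interval of integers. Therefore, the cardinalities of $J\cap s_j$ and $J\cap s_{j+1}$ differ by at most $1$. This gives $\|f_{s_j}-f_{s_{j+1}}\|\le1/m$, and hence
\begin{equation}\label{eq: short}
\|c_j-c_{j+1}\|\le1/(8n)\quad\mbox{for }1\le j<n. \tag{6.3}
\end{equation}

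Next, define points of $X_n(T)$ by $x_0=0$ and
\[
x_j=(j-1)\chi_I+\chi_{I\setminus(F(s_1)\cup\dots\cup F(s_j))}\quad\mbox{for }1\le j\le n.
\]
Since the sets $F(s_j)\cap I$ are pairwise disjoint, $x_j-x_{j-1}=\chi_{I\setminus F(s_j)}$. Thus, $x_{j-1}$ and $x_j$ agree on $F(s_j)$. By \eqref{eq: finite} and \eqref{eq: short},
\[
c_n(x_n)-c_1(x_0)=\sum_{j=1}^n\bigl(c_j(x_j)-c_j(x_{j-1})\bigr)+\sum_{j=1}^{n-1}\bigl(c_{j+1}(x_j)-c_j(x_j)\bigr)\le\frac14.
\]
On the other hand, $\varphi_{s_1}(x_0)=0$, while $\varphi_{s_n}(x_n)\ge(n-1)/n\ge3/4$ because $s_n\subseteq I$. By \eqref{eq: close}, $c_n(x_n)-c_1(x_0)\ge1/2$, a contradiction.
\end{proof}

We recall that a compact space is \emph{Corson compact} if it embeds in some $\mathbb R^\Gamma$ so that each point has countable support. A Banach space is \emph{weakly Lindel\"of determined} if its dual unit ball is Corson compact in the weak$^*$ topology. By \cite{AMN88}, if $X$ is Corson compact and each Radon probability measure on $X$ has separable support, then $C(X)$ is weakly Lindel\"of determined.

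\begin{proposition}\label{prop: Corson}
If $T=T(S)$, then $X(T)$ is Corson compact and $C(X(T))$ is weakly Lindel\"of determined.
\end{proposition}

\begin{proof}
Segments of $T$ are countable, so each point of $X_n(T)$ has countable support. Use a separate copy of $T$ for each $n$, add a coordinate for the characteristic function of each $X_n(T)$, and send the point at infinity to $0$. This embedding shows that $X(T)$ is Corson compact.

Let $\mu$ be a Radon probability measure on $X(T)$, and fix $n$. The clopen sets $O_t=\{x\in X_n(T):x(t)\ne0\}$ are disjoint for incomparable $t$. Therefore, each antichain in $\{t:\mu(O_t)\ge1/k\}$ has at most $k$ elements. By Dilworth's decomposition theorem \cite{Dil50b}, this set is a union of $k$ linearly ordered sets, and so is countable. Thus, $\mu(O_t)=0$ for all but countably many $t$, and the support of $\mu$ meets $X_n(T)$ in a compact metrizable set. As this holds for each $n$, the support of $\mu$ is separable.
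\end{proof}

\begin{proof}[Proof of Theorem~\ref{intro: counterexample}]
Let $X=X(T)$, where $T$ is $\omega_1$ or $T(S)$. A uniformly continuous retraction of the unit ball of $C(X)^{**}$ onto that of $C(X)$, composed with the linear map of Lemma~\ref{lem: bidual}, would contradict Theorem~\ref{thm: no retraction}. So would a Lipschitz retraction of $B(X)$ onto $C(X)$. If $T=\omega_1$, then $X$ has weight at most $\aleph_1$, and the weight is uncountable by Theorem~\ref{intro: monotone}. If $T=T(S)$, apply Proposition~\ref{prop: Corson}.
\end{proof}

\section{Comparing the results}\label{sec: summary}

The classes of compact spaces that we have considered are related as follows, where the arrows are inclusions.
\[
\begin{tikzcd}[column sep=1.6pc]
\text{monotonically normal} \arrow[d] & \text{metrizable} \arrow[l] \arrow[d] \arrow[r] & \text{Eberlein} \arrow[d] \\
\text{monotone interpolation} & \kappa\text{-metrizable} \arrow[l] & \text{Corson}
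\end{tikzcd}
\]
We have shown that:
\begin{enumerate}
\item $C(X)$ is a $2$-absolute Lipschitz retract for every $X$ in the left square (Theorem~\ref{intro: monotone}).
\item $C(X)$ is a $4$-absolute Lipschitz retract for every Eberlein compact $X$ (Theorem~\ref{intro: Eberlein}).
\item $C(X)$ is not an absolute Lipschitz retract for some Corson compact $X$, and for some $X$ of the least possible weight $\aleph_1$ (Theorem~\ref{intro: counterexample}).
\end{enumerate}
Monotonically normal spaces are hereditarily normal \cite{HLZ73}, while $[0,1]^{\omega_1}$ and the Eberlein compact space $A\times B$ of Section~\ref{sec: Eberlein} are not. Thus, both (1) and (2) reach beyond the monotonically normal case of \cite{Mon26}.

We do not know whether the constant $4$ in (2) is optimal. We also leave undecided the cases of Talagrand and Gul'ko compacta, which lie between the classes in (2) and (3).

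\appendix

\section*{Appendix: Interlacing sets in trees}

We prove Lemma~\ref{lem: interlacing}, first for $\omega_1$ by repeated pressing down, and then for $T(S)$ by passing to a generic branch.

\begin{proof}[Proof of Lemma~\ref{lem: interlacing} for $T=\omega_1$]
By downward recursion on $|u|$, we define a finite set $F(u)$ and a stationary set $Z(u)$ for each $u\subseteq\omega_1$ with $|u|<m$. For each nonzero limit ordinal $\xi$ above all elements of $u$, the finite set $F(u\cup\{\xi\})\cap\xi$ is bounded below $\xi$. By Fodor's lemma, one bound works for stationarily many $\xi$. A countable ordinal has only countably many finite subsets, so there are a finite set $F(u)$ and a stationary set $Z(u)$ of such $\xi$ with
\[
F(u\cup\{\xi\})\cap\xi=F(u)\quad\mbox{for all }\xi\in Z(u).
\]

We now choose $t_i$ and finite sets $\Delta_i$ for $i=1,\dots,nm$ in turn. Let
\[
u_i=\{t_k:k<i\mbox{ and }k\equiv i\pmod n\},
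\]
so that $|u_i|<m$. Pick $t_i\in Z(u_i)$ above $t_1,\dots,t_{i-1}$ and above all elements of $F(\varnothing)\cup\Delta_1\cup\dots\cup\Delta_{i-1}$, and set $\Delta_i=F(u_i\cup\{t_i\})\setminus F(u_i)$. Every element of $\Delta_i$ is at least $t_i$, so the sets $\Delta_i$ are pairwise disjoint. By construction,
\[
F(s_j)=F(\varnothing)\cup\bigcup\{\Delta_i:i\equiv j\pmod n\}.
\]
Since $F(\varnothing)$ lies below $t_1$, it misses $I$. Thus, the sets $F(s_j)\cap I$ are pairwise disjoint.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem: interlacing} for $T=T(S)$]
We use the theorem of Baumgartner, Harrington, and Kleinberg \cite{BHK76} that, for stationary $S$, forcing with $T(S)$ preserves $\omega_1$. Here end-extensions are stronger conditions. A generic filter $G$ is a downward closed linearly ordered subset of $T$ of order type $\omega_1$. The case just proved is a theorem of ZFC, so in the generic extension it applies to $G$ and the assignment $s\mapsto F(s)\cap G$. We obtain $t_1<\dots<t_{nm}$ in $G$. Because $G$ is downward closed, the interval $I$ is the same in $G$ and in $T$, and hence the sets $F(s_j)\cap I$ are pairwise disjoint. The finite sequence $t_1,\dots,t_{nm}$ lies in the ground model, and this property of it refers only to the given $T$ and $F$. Consequently, the sequence has the same property in the ground model.
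\end{proof}

\end{document}
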